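# On the Kupka–Smale theorem for differential equations with state-dependent delays

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider autonomous systems with finitely many prescribed delays, which may be constant, state-dependent or nested. We prove that for a residual set of smooth right-hand sides all equilibria and periodic solutions are hyperbolic, and all connections between them are transversal. No monotonicity of the time lag functions, no analyticity and no sign condition on the feedback is assumed.

**AMS(MOS) subject classification:** 34K43, 34K13, 37C20

**Keywords:** State-dependent delay, differentiability with respect to parameters, generic hyperbolicity, transversality.

## 1. Introduction

The subject of this paper is the state-dependent delay differential equation (SD-DDE)
$$\dot x(t)=f\bigl(x(u_0(t)),x(u_1(t)),\dots,x(u_m(t))\bigr),\qquad x(t)\in\mathbb R^n, \tag{1.1}$$
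with the time lag functions
$$u_0(t)=t,\qquad u_j(t)=t-\tau_j\bigl(x(u_0(t)),\dots,x(u_{j-1}(t))\bigr),\quad j=1,\dots,m. \tag{1.2}$$
The integers $n,m\ge1$ and the $C^\infty$ functions $\tau_j:\mathbb R^{nj}\to(0,r]$ are arbitrary but fixed. The parameter is $f\in\Theta:=C^\infty(\mathbb R^{n(m+1)},\mathbb R^n)$, where $\Theta$ carries the topology of locally uniform convergence of all derivatives. This is the class used in numerical bifurcation analysis [22]. It contains all equations with finitely many constant delays. After a cut-off of the delays it also contains smooth equations of the types studied in [2, 3, 18].

Our goal is the following statement (Theorem 6.3).

> *For every $f$ in a residual subset of $\Theta$, all equilibria and periodic solutions of (1.1) are hyperbolic, and their stable and unstable manifolds intersect transversally.*

For ordinary differential equations this is the theorem of Kupka [14] and Smale [23]. Mallet-Paret [16] proved generic hyperbolicity for $\dot x(t)=F(x_t)$ with $F$ smooth on the space of continuous functions; see [6] for an account and [17] for an announcement concerning equations of Mackey–Glass type. Hale and Lin [5, 15] developed the Fredholm theory of connecting orbits in that setting. For parabolic equations see [1]. We know of no theorem of this kind for state-dependent delays, and of no proof of the transversality statement for several constant delays. There are two obstacles.

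The first is smoothness with respect to (wrt) parameters. Sard's theorem requires a number of derivatives which cannot be bounded in advance. The semiflow of an SD-DDE is $C^1$ on the solution manifold [10, 24], but this manifold and the local stable manifolds need not be $C^2$ [13]. Second derivatives wrt parameters were obtained in a Sobolev norm in [3]. Hartung [9] obtained them pointwise, for piecewise monotone time lags and compatible initial data, and noted that his method does not give third derivatives. For periodic solutions Sieber [21] found a finite-dimensional reduction which is smooth of every order. We extend it to connecting solutions.

The second obstacle is more serious. A perturbation of $f$ cannot distinguish two times at which the arguments of $f$ agree, so the curve traced by these arguments has to be controlled where it overlaps itself. For constant delays one can use the analyticity of periodic solutions of analytic equations [20]. This analyticity can fail when the delay varies [19], and no unique continuation theorem is available in its place. We replace unique continuation by the computation of a Fredholm index. Floquet multipliers are then removed from the unit circle by analytic continuation to *complex* perturbations of $f$.

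The paper is arranged as follows. Section 2 contains the definitions and the linear theory. Section 3 gives differentiability of every order wrt parameters, by an implicit function argument on a scale of spaces in the spirit of [12, 21]. In Section 4 we show that for generic $f$ all coincidences along a solution persist to first order, and therefore propagate along the delays. The first step is a variant of Henry's transversality theorem [11], and the second resembles rigid synchrony in networks [4]. The main result of Section 5 is generic hyperbolicity (Theorem 5.7). Transversality is proved in Section 6.

## 2. Notations and preliminaries

We write $C=C([-r,0],\mathbb R^n)$, $C^1=C^1([-r,0],\mathbb R^n)$ and $x_t=x(t+\cdot)|_{[-r,0]}$. A map between open subsets of Fréchet spaces is *smooth* if all its iterated directional derivatives exist and are jointly continuous [8].

Solutions of (1.1) are defined on $\mathbb R$. Differentiation of (1.1) shows that a bounded solution has bounded derivatives of every order. Two solutions which agree on an interval of length $r$ agree afterwards [10]. Periodic solutions are understood to be nonconstant.

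Put $\mathbf x=(\mathbf x_0,\dots,\mathbf x_m)$, where $\mathbf x_j=x\circ u_j$. Then (1.1) reads $\dot x=f(\mathbf x)$. The derivative $\mathbf z$ of the map $x\mapsto\mathbf x$ in the direction $z$ is given by
$$\mathbf z_0=z,\qquad \mathbf z_j=z(u_j)-\dot x(u_j)\,D\tau_j(\mathbf x_0,\dots,\mathbf x_{j-1})(\mathbf z_0,\dots,\mathbf z_{j-1}). \tag{2.1}$$
Thus $\mathbf z(t)=Q(t)\bigl(z(u_j(t))\bigr)_{j=0}^m$, where the invertible matrix $Q(t)$ is determined by $\mathbf x(t)$ and the $\dot x(u_j(t))$. The variational operator of a solution $x$ is
$$Lz:=\dot z-Df(\mathbf x)\mathbf z .$$
For $z=\dot x$ we have $\mathbf z=\dot{\mathbf x}$ and $L\dot x=0$.

A *word* is a finite, possibly empty, composition $w=u_{j_1}\circ\dots\circ u_{j_k}$, labelled by its indices. Let
$$\hat x(t):=\bigl(x(w(t))\bigr)_w .$$
This is a point of a countable product of copies of $\mathbb R^n$, on which we fix a translation invariant product metric. By (1.1), (1.2) and the chain rule, $x^{(k)}(w(t))$, $w(t)-t$ and all their derivatives are smooth functions of finitely many coordinates of $\hat x(t)$. These functions are the same for all solutions. We write
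$$t\sim s\ \text{ if }\ \hat x(t)=\hat x(s),\qquad Z_c:=\{t:\ t\sim t+c\}.$$
The set $Z_c$ is closed, and
$$w(t+c)=w(t)+c\quad\text{and}\quad w(t)\in Z_c\qquad\text{for } t\in Z_c. \tag{2.2}$$
If $x$ is bounded, the iterates $u_1^k(t)$ tend to $-\infty$.

**Lemma 2.1.** *Let $x$ be a bounded nonconstant solution and $t_0\in\mathbb R$. There is a word with $\dot x(w(t_0))\ne0$, and there is a word with $\frac d{dt}(x\circ w)(t_0)\ne0$.*

**Proof.** Suppose $\dot x(w(t_0))=0$ for all $w$, and let $\omega(s):=\sup_w|x(w(t_0)+s)-x(w(t_0))|$. Let $t=w(t_0)$. Since $x$ is Lipschitz continuous, induction on $j$ gives
$$|u_j(t+s)-u_j(t)-s|+|x(u_j(t+s))-x(u_j(t))|\le K\omega(s),$$
with $K$ independent of $w$ and $s$. Hence $|\dot x(t+s)|=|f(\mathbf x(t+s))-f(\mathbf x(t))|\le K'\omega(s)$. Gronwall's lemma yields $\omega=0$, so $x$ is constant. This proves the first statement.

If all $x\circ w$ had zero derivative at $t_0$, so would all $w(t)-t$. Then $\dot w(t_0)=1$ and $\dot x(w(t_0))=0$ for all $w$. $\Box$

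**Lemma 2.2.** *If $w\in C^2(\mathbb R,\mathbb R)$, then $z\mapsto z\circ w$ is continuous on $H^1_{\rm loc}$.*

**Proof.** Let $J$ be a compact interval. Between two points with the same value of $w$ there is a zero of $\dot w$. Hence
$$\sum_{t\in J,\ w(t)=s}|\dot w(t)|\le\max_J|\dot w|+\int_J|\ddot w|=:K .$$
For smooth $z$ the area formula gives $\int_J|\dot z(w)|^2\dot w^2\le K\int_{w(J)}|\dot z|^2$. The claim follows by density. $\Box$

An equilibrium is *hyperbolic* if it has no characteristic root on the imaginary axis. For a $T$-periodic solution $p$, the monodromy operator $z_0\mapsto z_T$ of $Lz=0$ on the complexification of $C$ has a compact power and fixes $\dot p_0\neq 0$. Let $U$ be the operator induced on the quotient by $\mathbb C\dot p_0$. A number $\mu\ne0$ is an eigenvalue of $U$ if and only if there is a solution of $Lz=0$, $t\ge0$, with $z_0\notin\mathbb C\dot p_0$ and
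$$z(t+T)=\mu z(t)+\kappa\dot p(t),\qquad t\ge-r, \tag{2.3}$$
for some $\kappa\in\mathbb C$. The solution $p$ is *hyperbolic* if $U$ has no eigenvalue of modulus one.

A solution $x$ which is neither constant nor periodic is *connecting* if there are constant or periodic solutions $p^\pm$ such that $x(t)-p^\pm(t)\to0$ exponentially as $t\to\pm\infty$. By interpolation, all derivatives of these differences decay at any smaller exponential rate. Fix $\eta>0$ so small that no characteristic or Floquet exponent $\lambda$ of $p^\pm$ satisfies $0<|\operatorname{Re}\lambda|\le\eta$. We call $x$ *transversal* if for every $t_0$ each $\varphi\in C^1$ can be written as $\varphi=z^u_{t_0}+z^s_{t_0}$, where $Lz^u=0$ for $t\le t_0$, $Lz^s=0$ for $t\ge t_0$, and both functions are $O(e^{\eta|t|})$.

These are the usual notions. Indeed, let $p^\pm$ be hyperbolic, and apply the $C^1$ theory of [10, 24] to a time map or a Poincaré map. Every nontrivial orbit in the intersection of the unstable and stable sets then converges exponentially with asymptotic phase. The tangent vectors of the two invariant manifolds along it are the segments $z^u_{t_0}$ and those $z^s_{t_0}$ which are tangent to the solution manifold.

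To a connecting solution we attach the Hilbert spaces
$$X:=e^{\eta|t|}H^1(\mathbb R,\mathbb R^n),\qquad Y:=e^{\eta|t|}L^2(\mathbb R,\mathbb R).$$
For a $T$-periodic solution $x$ we put $Y:=L^2(\mathbb R/T\mathbb Z,\mathbb R)$, and $X$ is the space of those $z\in H^1_{\rm loc}$ for which
$$z(t+T)-z(t)=-T'\dot x(t)$$
with a constant $T'=T'(z)$. In the periodic case $L:X\to Y^n$ is Fredholm, since on periodic functions it is a compact perturbation of $d/dt$. The corresponding facts on the line are essentially those of [5, 15].

**Lemma 2.3.** *Let $x$ be a connecting solution.*

(i) *Suppose $\beta^\pm$ is not the real part of an exponent of $p^\pm$, and $\varrho>0$ is smooth and equals $e^{\beta^\pm t}$ near $\pm\infty$. Then $L:\varrho H^1\to\varrho L^2$ and $L:\varrho C^1_0\to\varrho C_0$ are Fredholm, where the index $0$ means decay at $\pm\infty$. In particular $L:X\to Y^n$ is Fredholm.*

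(ii) *There are $d_0$ and $a_0$ such that for every $a\le a_0$ the space $\{z|_{(-\infty,a]}:z\in X,\ Lz=0\text{ on }(-\infty,a]\}$ has dimension at most $d_0$.*

(iii) *If $LX=Y^n$, then $x$ is transversal.*

**Proof.** (i) Let $L^\pm$ belong to $p^\pm$. By Floquet theory and variation of constants [7, Chapters 6–8], $L^\pm$ is invertible in both pairs of spaces with the weight $e^{\beta^\pm t}$. Indeed, once the weight is removed, its Green's function decays exponentially away from the diagonal.

Take smooth $\chi^\pm$ supported in $\pm t\ge-1$ with $(\chi^-)^2+(\chi^+)^2=1$. The operators $[L^\pm,\chi^\pm]$, $(L-L^\pm)\chi^\pm$ and $\chi^\pm(L-L^\pm)$ contain no derivative of $z$. Their norms on $|t|\ge t_0$ tend to zero as $t_0\to\infty$, since the coefficients and time lags converge and $z$ is Hölder continuous. So they are compact, and $\sum_\pm\chi^\pm(L^\pm)^{-1}\chi^\pm$ inverts $L$ modulo compact operators.

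(ii) Let $L^a$ equal $L$ for $t\le a$ and $L^-$ for $t>a$. For sufficiently negative $a$ it is close to $L^-$, hence injective on $e^{-\eta t}H^1(\mathbb R)$. Consider the segments at time $a$ whose forward solutions under $L^-$ decay at a rate faster than $e^{-\eta t}$. They form a subspace of $C$ of finite codimension $d_0$, independent of $a$. If $z$ is as in (ii) and $z_a$ lies in this subspace, then $z|_{(-\infty,a]}$ extends to an element of $\ker L^a$, so it is zero.

(iii) Let $y$ solve $Ly=0$ for $t\ge t_0$ with $y_{t_0}=\varphi$. Extend $y$ to a locally Lipschitz function vanishing near $-\infty$. Choose $z\in X$ with $Lz=Ly$, and put $z^u=y-z$, $z^s=z$. $\Box$

## 3. Differentiability of every order wrt the parameters

Consider the auxiliary equation
$$y'(s)=\mathcal N(y,\lambda)(s):=\Phi\bigl(s,y(v_0),\dots,y(v_m),\lambda\bigr), \tag{3.1}$$
where $v_0=s$ and $v_j=s-\Psi_j(s,y(v_0),\dots,y(v_{j-1}),\lambda)$. Here $\lambda$ varies in an open subset $\Lambda$ of a Fréchet space, and $\Phi,\Psi_j$ are smooth. We treat two cases.

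* **(P)** $\Phi$ and $\Psi_j$ are $1$-periodic in $s$, and $E^k:=C^k(\mathbb R/\mathbb Z,\mathbb R^n)$.
* **(C)** On each of two half-lines $\pm s\ge s_0$, the functions $\Phi,\Psi_j$ are $1$-periodic in $s$ and $\Phi(s,0,\lambda)=0$. For a fixed $\beta>0$, $E^k$ is the Banach space of $C^k$ functions with $e^{\beta|s|}y^{(i)}(s)\to0$ as $|s|\to\infty$, $i\le k$.

In both cases $E^\infty:=\bigcap_kE^k$ is a separable Fréchet space.

**Lemma 3.1.** *Let $(y^0,\lambda^0)\in E^\infty\times\Lambda$ solve (3.1), and suppose the linearization wrt $y$ is Fredholm from $E^1$ to $E^0$. Then there are a bounded linear map $\Pi:E^1\to\mathbb R^d$ and a smooth map $\mathcal Y$ from a neighborhood of $(\Pi y^0,\lambda^0)$ into $E^\infty$ such that $\Pi\mathcal Y(\xi,\lambda)=\xi$, and every solution $(y,\lambda)$ near $(y^0,\lambda^0)$ satisfies $y=\mathcal Y(\Pi y,\lambda)$.*

**Proof.** The $k$th $s$-derivative of $\mathcal N$ is a polynomial in derivatives of $\Phi,\Psi_j$ and in the $y^{(i)}(v_j)$ with $i\le k$. Each differentiation wrt $(y,\lambda)$ raises this order by at most one. As in (2.1), $D_1\mathcal N(y,\lambda)h$ contains no derivative of $h$. In case (C) every term has, for large $|s|$, a factor decaying like an element of $E^0$, because $\Phi(s,0,\lambda)=0$. Finally, $v_j-s$ is bounded, and the (weighted) $k$th derivative of an element of $E^k$ is uniformly continuous. These observations give:

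(a) $\mathcal N:E^k\times\Lambda\to E^k$ is continuous for $k\ge1$, and smooth for $k=\infty$.

(b) $\mathcal N:E^1\times\Lambda\to E^0$ has a partial Fréchet derivative $D_1\mathcal N$, which is continuous in the operator norm.

(c) $(y,\lambda,h)\mapsto D_1\mathcal N(y,\lambda)h$ is continuous from $E^\infty\times\Lambda\times E^k$ to $E^k$ for $k\ge1$.

Choose $\Pi$ bijective on the kernel of the linearization, and choose a finite-dimensional complement $F\subset E^\infty$ of its range. For $q\in F$ put
$$\mathcal F(y,q;\xi,\lambda):=\bigl(y'-\mathcal N(y,\lambda)-q,\ \Pi y-\xi\bigr).$$
By (b) and the implicit function theorem with a continuous parameter, $\mathcal F=0$ has a locally unique solution $(y,q)\in E^1\times F$, continuous in $\nu:=(\xi,\lambda)$. The equation $y'=\mathcal N+q$ and (a) show inductively that it is continuous into $E^\infty\times F$.

Let $R(y,\lambda)$ be the inverse of $D_{(y,q)}\mathcal F$. The same induction, using (c), shows that $R(y,\lambda)h$ is jointly continuous in the $E^\infty$ topologies. A jointly continuous family of inverses of a smooth family of linear maps is smooth [8, Theorem I.5.3.1]. So $R$ is smooth.

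A difference quotient of $(y,q)$ in a direction $\nu'$ solves the linear equation obtained by averaging the derivatives of $\mathcal F$ over a segment. By (b) it converges in $E^1\times F$, and then by (c) in every $E^k\times F$. The limit is $-R(y,\lambda)D_\nu\mathcal F(y,q;\nu)\nu'$, which is a smooth function of $(y,q,\nu,\nu')$. By induction $\nu\mapsto(y,q)$ is smooth. $\Box$

**Theorem 3.2.** *There are countably many smooth maps, called charts,*
$$\mathbb R^d\times\Theta\supset O\ni(\xi,f)\mapsto(x,T)\in C^\infty(\mathbb R,\mathbb R^n)\times(0,\infty),$$
*with $O$ open and $d$ depending on the chart, which have the following properties.*

(i) *For every $f$, each periodic solution $x$ with a period $T$ is the value of a chart at some $(\xi,f)$. All values of this chart are periodic functions with their periods, and $\xi$ is a continuous linear function of $(x(T\,\cdot),T)$. If $x$ also solves (1.1) for some $\tilde f$ close to $f$, then $(x,T)$ is also the value at $(\xi,\tilde f)$.*

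(ii) *For every $f$, each connecting solution is the value of a chart at some $(\xi,f)$. On these charts we put $T=1$.*

*In both cases the first derivatives of $x$ wrt $(\xi,f)$ at this point belong to $X$.*

The values of a chart need not all be solutions.

**Proof.** (i) The function $P(s)=x(Ts)$ satisfies an equation $P'=\mathcal M_T(P)$ of type (P) with $\lambda=(T,f)$. Its linearization is a compact perturbation of $d/ds$. Apply Lemma 3.1, and take $(\Pi P,T)$ as the new $\xi$. By Lindelöf's theorem, countably many of the resulting neighborhoods cover all solutions $(P,T,f)$. This construction also covers constant $P$.

(ii) Let $T^\pm$ be periods of $p^\pm$, arbitrary for an equilibrium. Fix a smooth $\chi:\mathbb R\to[0,1]$ which equals $0$ for $s\le-1$ and $1$ for $s\ge1$. Put $\vartheta(s):=\int_0^s((1-\chi)T^-+\chi T^+)$. Then
$$x\circ\vartheta=(1-\chi)P^-+\chi P^++y,$$
where $P^\pm$ are $1$-periodic solutions of $P'=\mathcal M_{T^\pm}(P)$, and $y\in E^\infty$ in the sense of (C) for all small rational $\beta$.

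Write (1.1) in the time $s$ as $(x\circ\vartheta)'=\mathcal M(x\circ\vartheta)$. Near $\pm\infty$ the operator $\mathcal M$ coincides with $\mathcal M_{T^\pm}$. The function $y$ satisfies
$$y'=\mathcal M\bigl((1-\chi)P^-+\chi P^++y\bigr)-(1-\chi)\mathcal M_{T^-}(P^-)-\chi\mathcal M_{T^+}(P^+)-\chi'(P^+-P^-).$$
This equation is of type (C), locally in $\lambda=(P^\pm,T^\pm,f)$, even if the smooth periodic functions $P^\pm$ are not solutions. For small $\beta$ its linearization is Fredholm by Lemma 2.3 (i). Apply Lemma 3.1, substitute for $P^\pm$ the maps of part (i), and use Lindelöf's theorem again. A parameter derivative $z$ of $x$ satisfies $|z(t)|+|\dot z(t)|=O(1+|t|)$, so $z\in X$. $\Box$

## 4. Persistent variations

In this section $x$ is a periodic solution with minimal period $T$, or a connecting solution. In the latter case $T:=1$ and $T':=0$.

A *relation* is a function $R(x,T,t_1,\dots,t_k)$ which is an affine combination, with rational coefficients, of $T$, the numbers $u_j(t_i)$ and $\dot u_j(t_i)$ for $0\le j\le m$, and the components of $\mathbf x(t_i)$ and $\dot{\mathbf x}(t_i)$.

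**Definition 4.1.** A smooth $z\in X$ is a *persistent variation* for $g\in\Theta$ if $Lz=g\circ\mathbf x$ and the following holds. For any finitely many times $t_i$ there are numbers $t_i'$ such that every relation with $R(x,T,(t_i))=0$ satisfies
$$\frac d{d\varepsilon}R\bigl(x+\varepsilon z,\,T+\varepsilon T',\,(t_i+\varepsilon t_i')\bigr)\Big|_{\varepsilon=0}=0 .$$

**Lemma 4.2.** *There is a residual set $\Theta_1\subset\Theta$ such that for $f\in\Theta_1$ every periodic or connecting solution has a persistent variation for every $g\in\Theta$.*

**Proof.** Fix a chart and $k\ge0$, and write $\nu=(\xi,t_1,\dots,t_k)$. The relations and the components of $\dot x(q)-f(\mathbf x(q))$, $q\in\mathbb Q$, form a countable family of smooth functions of $(\nu,f)$. For a finite tuple $\phi$ from this family, let $B$ be the set on which $\phi=0$ and $D\phi$ is onto, but $D_\nu\phi$ is not. We claim that the projection of $B$ to $\Theta$ is meager.

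Near a given point of $B$, the map $D\phi$ is already onto on $\mathbb R^{d+k}\times G$ for some finite-dimensional $G\subset\Theta$. Take a smaller closed product neighborhood with compact first factor. The part of $B$ in it has a closed projection. In each coset $f+G$ this projection consists of critical values of the projection of the finite-dimensional $C^\infty$ manifold $\{\phi=0\}$ to $f+G$. By Sard's theorem it is nowhere dense. Lindelöf's theorem proves the claim.

Let $\Theta_1$ be the complement of all these meager sets, and let $f\in\Theta_1$. Among the functions vanishing at $(\nu,f)$, choose a maximal system $\phi_1,\dots,\phi_l$ with independent $\nu$-derivatives. By the choice of $\Theta_1$, the full derivative of any other function of the family which vanishes at $(\nu,f)$ is a linear combination of the $D\phi_i$. So for given $g$ there is $\nu'=(\xi',(t_i'))$ such that all these derivatives annihilate $(\nu',g)$.

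For each finite set of times, the possible $\xi'$ form a nonempty affine subspace of $\mathbb R^d$, which decreases as the set grows. One of minimal dimension is contained in all the others. For $\xi'$ in it, the derivative of the chart in the direction $(\xi',g)$ is a persistent variation. $\Box$

**In all remaining lemmas, and in Theorem 4.5, we assume $f\in\Theta_1$.**

Let $Z\subset\mathbb R$ be closed. A *regular term* on $Z$ is a finite sum $(\mathcal Bz)(t)=\sum_kB_k(t)z(v_k(t))$, where $B_k$ and $v_k$ are continuous on $Z$ and do not depend on $z$ or $g$.

**Lemma 4.3.** *Let $A_i$ and $\gamma_i$ be finitely many continuous functions on $Z$. Suppose that*
$$\sum_iA_i(t)g(\gamma_i(t))=(\mathcal Bz)(t),\qquad t\in Z,$$
*for every $g$ and its persistent variations $z$. Then, for every $y$, the function $t\mapsto\sum_{i:\gamma_i(t)=y}A_i(t)$ is continuous on $Z$. It vanishes if $Z$ is perfect and all level sets of the $\gamma_i$ are countable.*

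**Proof.** Let $e\in\mathbb R^n$, and let $g^k$ be uniformly bounded and converge pointwise to $e1_{\{y\}}$. Since $L$ is Fredholm, the corresponding variations can be written as $z^k=\bar z^k+\tilde z^k$, with $\bar z^k$ bounded in $X$ and $\tilde z^k\in\ker L$. Along a subsequence $\bar z^k$ converges locally uniformly. Then $\mathcal B\tilde z^k$ converges pointwise in a finite-dimensional space of continuous functions, so its limit is continuous. This proves the first statement. The second follows because the complement of a countable set is dense in a perfect set. $\Box$

**Lemma 4.4.**

(i) *$\dot x$ has at most countably many zeros.*

(ii) *Each $\dot u_j$ has at most countably many zeros.*

(iii) *For all $t$ outside a countable set, $\mathbf x(s)=\mathbf x(t)$ implies $s\sim t$.*

**Proof.** We use three elementary facts. A closed set is the union of a countable set and its perfect kernel. A smooth function which vanishes on a set without isolated points vanishes there with all its derivatives. A smooth function with countably many critical points has countable level sets.

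(i) Let $Z$ be the perfect kernel of $\{\dot x=0\}$. On $Z$ we have $\ddot x=0$, so the relations $\dot x(t)=0$ give $\dot z(t)=0$. That is, $g(\mathbf x)=-Df(\mathbf x)\mathbf z$ on $Z$. By Lemma 4.3, $\mathbf x$ is locally constant on $Z$. So locally on $Z$ the map $u_j$ is a translation and $x\circ u_j$ is constant. Hence $u_j(Z)\subset Z$, and Lemma 2.1 yields $Z=\emptyset$.

(ii) The claim is trivial for $j=0$. Assume it for all $i<j$, and suppose the perfect kernel $Z$ of $\{\dot u_j=0\}$ is not empty. By (2.1) the variation of $u_j$ has the form $-\sum_{i<j}A_iz(u_i)$, with smooth row vectors $A_i$. Taking $z=\dot x$ gives
$$\sum_{i<j}A_i\dot x(u_i)=1-\dot u_j=1\qquad\text{on } Z. \tag{4.1}$$
Since $\ddot u_j=0$ on $Z$, the relation $\dot u_j(t)=0$ shows that $\sum_{i<j}\dot u_iA_i\,g(\mathbf x(u_i))$ is a regular term on $Z$. For $t\in Z$, group the indices $i<j$ according to the value of $\mathbf x(u_i(t))$. By Lemma 4.3, the sum of $\dot u_iA_i$ over each group is zero.

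Choose $t\in Z$ at which all $\dot u_i$ and $\dot x(u_i)$, $i<j$, are nonzero, and which is not an isolated point of any set $\{\mathbf x\circ u_i=\mathbf x\circ u_k\}$. This excludes only countably many points. Within a group, both $\dot x(u_i)=f(\mathbf x(u_i))$ and $\dot u_i\dot x(u_i)$ are independent of $i$, hence so is $\dot u_i$. Therefore every group contributes zero to (4.1), a contradiction.

(iii) If $\mathbf x(s)=\mathbf x(t)$, then $\dot x(s)=\dot x(t)$. So the pairs with this property and $\dot x(t)\ne0$ lie on countably many graphs of diffeomorphisms $s=s(t)$, defined on compact intervals on which $\dot x\ne0$. For one such graph let $Z$ be the perfect kernel of $\{t:\mathbf x(s(t))=\mathbf x(t)\}$.

Differentiation gives $\dot s=1$ on $Z$. Hence all derivatives of $\mathbf x$, and therefore of the $u_j$, agree at $t$ and $s=s(t)$ for $t\in Z$. By (ii) and continuity, $\dot x(u_j(s))=\dot x(u_j(t))$, so $Q(s)=Q(t)$. The relations $\mathbf x(s)=\mathbf x(t)$ and $\dot{\mathbf x}(s)=\dot{\mathbf x}(t)$ give
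$$z(s)-z(t)=(t'-s')\dot x(t),\qquad\dot{\mathbf z}(s)-\dot{\mathbf z}(t)=(t'-s')\ddot{\mathbf x}(t).$$
By the first equation $t'-s'$ is a regular term. Multiply the second by $Q(t)^{-1}$ and use $Lz=g\circ\mathbf x$. We find that
$$\dot u_j(t)\bigl[g(\mathbf x(u_j(s)))-g(\mathbf x(u_j(t)))\bigr]$$
is a regular term for every $j$. Lemma 4.3, (ii) and continuity yield $\mathbf x(u_j(s))=\mathbf x(u_j(t))$ on $Z$.

Thus, for $t$ outside a countable set $\mathcal E$, a coincidence $\mathbf x(s)=\mathbf x(t)$ is inherited by all pairs $u_j(s),u_j(t)$. So (iii) holds outside $\bigcup_ww^{-1}(\mathcal E)$, and this set is countable by (ii). $\Box$

Let $\mathcal W$ be the closure in $X$ of the vector space of all persistent variations. Let $V\subset Y$ be the closed subspace of functions of the form $\gamma\circ\mathbf x$ with $\gamma$ Borel measurable.

**Theorem 4.5.**

(i) *$L\mathcal W=V^n$.*

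(ii) *A continuous $h\in Y$ belongs to $V$ if, for all $t$ outside a countable set, $s\sim t$ implies $h(s)=h(t)$.*

(iii) *For every $z\in\mathcal W$ and $c\in\mathbb R$ there is a number $\delta(c)$ such that*
$$z(t+c)-z(t)=\delta(c)\dot x(t),\qquad t\in Z_c. \tag{4.2}$$

**Proof.** (i) The functions $g\circ\mathbf x$ are dense in $V^n$, and a Fredholm operator maps closed subspaces onto closed subspaces.

(ii) By Lemma 4.4 (iii), $h$ is constant on the fibers of $\mathbf x$ outside a countable set. Exhaust almost all of the complement by increasing compact sets $K_i$. The induced function $\gamma$ is continuous on each $\mathbf x(K_i)$, hence Borel on their union.

(iii) By (2.2) and Lemma 2.1, a nonempty $Z_c$ contains a point $\bar t$ with $\dot x(\bar t)\ne0$. Let $t\in Z_c$, $s=t+c$ and $\bar s=\bar t+c$. For a persistent variation, the relations $x(s)=x(t)$, $x(\bar s)=x(\bar t)$ and $s-t=\bar s-\bar t$ give (4.2) with $\delta(c)=t'-s'=\bar t'-\bar s'$. This number is determined by $z(\bar s)-z(\bar t)$. So it does not depend on $t$, and (4.2) passes to the closure. $\Box$

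## 5. Hyperbolicity

Let $x=p$ be a periodic solution with minimal period $T$. By Lemma 2.1 there is a finite set $W$ of words with $\sum_{w\in W}|\dot p(w(t))|^2>0$ for all $t$. We split $z\in X$ as $z=\zeta+\sigma\dot p$, where
$$\sigma:=\frac{\sum_{w\in W}\dot p(w)\cdot z(w)}{\sum_{w\in W}|\dot p(w)|^2}. \tag{5.1}$$
Define
$$\mathcal A_1:=\{h\in H^1(\mathbb R/T\mathbb Z):h,\dot h\in V\},\qquad\mathcal A_0:=\{h\in\mathcal A_1:h(t)=h(s)\text{ whenever }t\sim s\}.$$
Both are closed subalgebras of $H^1(\mathbb R/T\mathbb Z)$ which contain the constants and the components of $\dot p$.

**Lemma 5.1.**

(i) *If $z\in\mathcal W$, then $\zeta\in\mathcal A_0^n$, $\dot\sigma\in V$, and $\sigma(t+c)-\sigma(t)=\delta(c)$ on $Z_c$.*

(ii) *Suppose $z\in X$ is smooth, $Lz=0$, and (4.2) holds for all $c$ and all $t\in Z_c$ outside a fixed countable set. Then $\zeta\in\mathcal A_1^n$ and $\dot\sigma\in V$.*

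**Proof.** Let $z$ be a persistent variation. By (2.2) and (4.2), $\mathbf z(t+c)-\mathbf z(t)=\delta(c)\dot{\mathbf p}(t)$ on $Z_c$. The equation $Lz=g\circ\mathbf p$ then gives $\dot z(t+c)-\dot z(t)=\delta(c)\ddot p(t)$. So $z(\cdot+c)-z-\delta(c)\dot p$ vanishes to first order on $Z_c$.

The coefficients in (5.1), their derivatives and the $\dot w$ agree at $t$ and $t+c$, and (5.1) assigns $\sigma=1$ to $\dot p$. Hence $\sigma(\cdot+c)-\sigma-\delta(c)$ and $\zeta(\cdot+c)-\zeta$ vanish to first order on $Z_c$. Now (i) follows from Theorem 4.5 (ii) and, for the closure, from Lemma 2.2.

In (ii) the same computation applies whenever all $w(t)$ avoid the exceptional set. By Lemma 4.4 (ii) this excludes only countably many $t$. $\Box$

The next lemma is our substitute for unique continuation.

**Lemma 5.2.**

(i) *If $z=\zeta+\sigma\dot p$ with some $\zeta\in\mathcal A_1^n$ and $\dot\sigma\in V$, and $Lz=0$, then $z\in\mathbb R\dot p$.*

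(ii) *For $h\in V$ the integral $\int_t^{t+c}h$ is independent of $t\in Z_c$. If $n\ge2$, it equals $\frac cT\int_0^Th$.*

(iii) *Some persistent variation has $T'\ne0$.*

**Proof.** Let $\mathcal A$ be $\mathcal A_0$ or $\mathcal A_1$, and put $V_0:=\{\dot h:h\in\mathcal A\}$. This is a closed subspace of $V$ consisting of functions of mean zero. If $\mathcal A=\mathcal A_1$, let $V_1:=V$. If $\mathcal A=\mathcal A_0$, let $V_1$ be the closed span of $V_0$ and the $\dot\sigma$ belonging to elements of $\mathcal W$. Put $H:=V\ominus V_0$ and $H_1:=V_1\ominus V_0$. Note that $\dim H\ge1$. With orthogonal projections denoted by $\Pi$, define
$$\iota(\zeta,h):=\zeta+\dot p\int_0^th,\qquad L^\sharp:=\Pi_VL\iota:\ \mathcal A^n\times H_1\to V^n .$$

Every function $\zeta+\sigma\dot p$ with $\zeta\in\mathcal A^n$ and $\dot\sigma\in V_1$ lies in the range of $\iota$. Indeed, $\sigma-\int_0^t\Pi_H\dot\sigma$ belongs to $\mathcal A$, and its product with $\dot p$ can be added to $\zeta$. By Lemma 5.1 (i) and Theorem 4.5 (i), $L^\sharp$ is therefore onto.

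The operator $L^\sharp$ is a compact perturbation of $(\zeta,h)\mapsto\dot\zeta+h\dot p$, so the latter has a range of finite codimension. The map $\zeta\mapsto\dot\zeta$ is onto $V_0^n$ and has an $n$-dimensional kernel. Hence
$$S=(S_1,\dots,S_n):H_1\to H^n,\qquad S_ih:=\Pi_H(\dot p_ih),$$
has a range of finite codimension, and $\dim\ker L^\sharp=\operatorname{ind}L^\sharp=n+\operatorname{ind}S$. Here $\dot p_i$ are the components of $\dot p$.

Regarded on all of $H$, the operator $S_1$ is *self-adjoint*, and its range has finite codimension. So it is Fredholm of index zero, and $H_1$ has finite codimension in $H$. For $n=1$ we obtain
$$\dim\ker L^\sharp=1-\dim(H/H_1).$$
For $n\ge2$, the range of $S$ meets $\{0\}\times H^{n-1}$ in a finite-dimensional space. So $H$ is finite-dimensional, and
$$\dim\ker L^\sharp=1-\dim(H/H_1)-(n-1)(\dim H-1).$$
But $(\dot p,0)\in\ker L^\sharp$. Therefore this element spans the kernel, $V_1=V$, and $\dim H=1$ if $n\ge2$.

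The choice $\mathcal A=\mathcal A_1$ gives (i). Now let $\mathcal A=\mathcal A_0$. For $t,\bar t\in Z_c$ the functional $\int_t^{t+c}-\int_{\bar t}^{\bar t+c}$ vanishes on $V_0$. By Lemma 5.1 (i) it vanishes on $V_1=V$. If $n\ge2$, then $V_0$ consists of all elements of $V$ with mean zero. This proves (ii). Finally, $\int_0^T\dot\sigma=-T'$. If (iii) failed, all elements of $V_1=V$ would have mean zero, whereas $1\in V$. $\Box$

**Lemma 5.3.** *If $\dot p(t_0)=0$, then $n=1$ and $\ddot p(t_0)\ne0$.*

**Proof.** The relations $\dot p(t_0)=0$ give $\dot z(t_0)\in\mathbb R\ddot p(t_0)$ for every persistent variation. This remains true when a multiple of $\dot p$ is added to $z$.

Let $e\in\mathbb R^n$. By Lemma 4.4 (i) there are $g^k$ with $g^k(\mathbf p(t_0))=e$ and $g^k\circ\mathbf p\to0$ in $Y^n$. On $\mathcal W+\mathbb R\dot p$ the operator $L$ has closed range, and its kernel is $\mathbb R\dot p$ by Lemmas 5.1 and 5.2. So, after adding multiples of $\dot p$, the corresponding variations $z^k$ tend to zero in $X$. Then $\dot z^k(t_0)=e+Df(\mathbf p(t_0))\mathbf z^k(t_0)\to e$. Hence $\mathbb R\ddot p(t_0)=\mathbb R^n$. $\Box$

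**Lemma 5.4.** *The set $\mathcal S:=\{c:Z_c\ne\emptyset\}$ and the boundary of each $Z_c$ are finite modulo $T$.*

**Proof.** By Lemma 2.1 there is $\varepsilon_0>0$ such that $\hat p$ is injective on every closed interval of length $\varepsilon_0$. In particular $Z_c\cap Z_{c'}=\emptyset$ if $0<|c-c'|\le\varepsilon_0$. We apply Lemma 5.2 (ii) to continuous functions of $\hat p$.

Let $t_1,t_2\in Z_c$ and $0<t_2-t_1\le\varepsilon_0$. Then Lebesgue measure on $[t_1,t_2]$ and on $[t_1+c,t_2+c]$ has the same image under $\hat p$. So the two injective arcs differ by a homeomorphism of $[t_1,t_2]$ which fixes $t_1$ and preserves Lebesgue measure. This is the identity. Thus
$$t_1,t_2\in Z_c,\quad 0<t_2-t_1\le\varepsilon_0\quad\Longrightarrow\quad[t_1,t_2]\subset Z_c, \tag{5.2}$$
which proves the statement on the boundary.

Suppose $\mathcal S$ is infinite modulo $T$. Then there are distinct $c_k\to c$ with $c_k\ne c$, and a strictly monotone sequence $t_k\in Z_{c_k}$ with limit $t_*\in Z_c$. Define a signed measure by
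$$\omega_k(\gamma):=\int_{t_k}^{t_k+c_k}\gamma(\hat p)-\int_{t_*}^{t_*+c}\gamma(\hat p)=\int_{t_*+c}^{t_k+c_k}\gamma(\hat p)-\int_{t_*}^{t_k}\gamma(\hat p). \tag{5.3}$$
Its total mass is $c_k-c\ne0$, and its support shrinks to $\hat p(t_*)$. If $n\ge2$, then $\omega_k(\gamma)=\frac{c_k-c}T\int_0^T\gamma(\hat p)$, a contradiction.

Let $n=1$. The measure $\omega_k$ does not change if $t_k,t_*$ are replaced by $w(t_k),w(t_*)$. Hence $w(t_*)\sim t_*$ for all words, and $\dot p(t_*)\ne0$ by Lemma 2.1. Put $y_*:=p(t_*)$. The points $u_1^l(t_*)=t_*-l\tau_1(y_*)$ are all equivalent, and an equivalence class is finite modulo $T$. So $l\tau_1(y_*)=l'T$ for some positive integers $l,l'$. Let
$$\lambda:=\dot u_1(t_*)=1-\tau_1'(y_*)\dot p(t_*).$$
We exclude every value of $\lambda$.

If $\lambda=1$, then $\tau_1'(y_*)=0$. The relation $l(t_*-u_1(t_*))=l'T$ gives $T'=0$ for all persistent variations. This contradicts Lemma 5.2 (iii).

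If $\lambda<0$, then $p(t_k)$ and $p(u_1(t_k))$ lie on opposite sides of $y_*$ for large $k$. The function $p$ is strictly monotone on the two short intervals in (5.3). So $\omega_k$ is concentrated where the coordinate $p$ lies strictly on the side of $p(t_k)$. The same holds with $p(u_1(t_k))$. Hence $\omega_k=0$, which is false.

If $0\le\lambda\ne1$, put $\psi:=u_1^l+l'T$. Then $\psi(t_*)=t_*$ and $\dot\psi(t_*)=\lambda^l\ne1$, so $t_*$ is an isolated fixed point of $\psi$. Let $J_k$ be the component of $Z_{c_k}$ containing $t_k$. For large $k$ it lies between $t_{k-1}$ and $t_{k+1}$, and by (2.2) and (5.2) it contains $\psi(t_k)$. Hence $\psi(J_k)\subset J_k$, and $J_k$ contains a fixed point of $\psi$. These fixed points accumulate at $t_*$, a contradiction. $\Box$

Let $\mathcal I$ be the space of those $g\in\Theta$ which vanish on $\mathbf p(\mathbb R)$. For $g\in\mathcal I+i\mathcal I$ the equation
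$$\dot z=\bigl(Df(\mathbf p)+Dg(\mathbf p)\bigr)\mathbf z$$
has the solution $\dot p$. Let $U(g)$ be its monodromy operator on the quotient by $\mathbb C\dot p_0$. For real $g$ this is the operator $U$ of $p$, regarded as a solution for $f+g$.

**Lemma 5.5.** *There is $g\in\mathcal I+i\mathcal I$ such that $U(g)$ has spectral radius less than one.*

**Proof.** We first find a smooth complex matrix function $M(t)$, constant on equivalence classes and with $M\dot{\mathbf p}=0$, such that the equation $\dot z=(Df(\mathbf p)+M)\mathbf z$ has no solution as in (2.3) with $|\mu|\ge1$.

*Case $n\ge2$.* By Lemma 5.3 we can write $z=\rho\dot p+\upsilon$ with $\upsilon\perp\dot p$. Choose $M$ so that the equation becomes $\dot z=\rho\ddot p-\upsilon$. Then $\dot\rho\dot p+\dot\upsilon=-\upsilon$, so $|\upsilon(t)|=e^{-t}|\upsilon(0)|$. Condition (2.3) with $|\mu|\ge1$ forces $\upsilon=0$, and then $\dot\rho=0$, for $t\ge0$. By (2.3) again, $z_0\in\mathbb C\dot p_0$.

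*Case $n=1$.* We may assume $\dot p(0)\ne0$. For small $\varepsilon>0$ put $q:=\dot p+i\varepsilon$ and $\chi:=i\varepsilon/q$. Choose $M$ so that the equation becomes
$$\dot z=\chi\,Df(\mathbf p)\mathbf z+\frac{\ddot p}q\,z .$$
It has the solution $\dot p$, so $M\dot{\mathbf p}=0$. With $z=\rho q$ it reads
$$\dot\rho=k_\varepsilon\,Df(\mathbf p)\mathbf z,\qquad k_\varepsilon:=i\varepsilon/q^2 .$$
The zeros of $\dot p$ are simple, so $\int_0^T|k_\varepsilon|$ stays bounded as $\varepsilon\to0$. Away from these zeros $k_\varepsilon\to0$ uniformly. Near them $k_\varepsilon=-\dot\chi/\ddot p$, where $|\chi|\le1$ and $\chi\to0$ off the zeros. Integration by parts therefore gives
$$\int_0^tk_\varepsilon\varphi\to0\qquad\text{if }\dot p(t)\ne0, \tag{5.4}$$
uniformly for $\varphi$ bounded in the Lipschitz norm.

Suppose there are solutions as in (2.3) with $|\mu|\ge1$ for a sequence $\varepsilon\to0$. Subtracting multiples of $\dot p$ and scaling, we may assume $z(0)=0$ and $|z_0|_C=1$. By Gronwall's lemma $\rho$ is uniformly bounded on $[0,T]$. Hence so are $\dot z=\chi Df(\mathbf p)\mathbf z+\rho\ddot p$ and $\kappa=z(T)/\dot p(0)$. The identity
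$$z(t)=\mu^{-1}\bigl(z(t+T)-\kappa\dot p(t)\bigr)$$
shows that $z$ is uniformly Lipschitz on $[-r,T]$. Now (5.4) gives $z\to0$ uniformly on $[0,T]$. Then $\kappa\to0$, and the same identity gives $z_0\to0$. This is a contradiction, so every small $\varepsilon$ works.

It remains to approximate $M$ by some $Dg(\mathbf p)$. By Lemmas 4.4 and 5.4, almost every $t$ has the following property: $\dot p(t)\ne0$, and $\mathbf p(s)=\mathbf p(t)$ implies that $t$ is an interior point of $Z_{s-t}$. Near such a point $\mathbf p(t)$, the set $\mathbf p(\mathbb R)$ is a single embedded arc and $M$ is a smooth function on it. Let $\vartheta$ be a smooth local left inverse of $\mathbf p$, and put
$$g(y):=M(\vartheta(y))\bigl(y-\mathbf p(\vartheta(y))\bigr).$$
On the arc, $g=0$ and $Dg=M$. A partition of unity yields $g\in\mathcal I+i\mathcal I$ with $Dg(\mathbf p(t))=\alpha(t)M(t)$, where $0\le\alpha\le1$ and $\int_0^T(1-\alpha)$ is as small as we wish. By Gronwall's lemma the monodromy operators are then close in norm, and the spectral radius is upper semicontinuous. $\Box$

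**Lemma 5.6.** *There are arbitrarily small $g\in\mathcal I$ such that $p$ is hyperbolic for $f+g$.*

**Proof.** Let $g_1+ig_2$ be given by Lemma 5.5. Put $U(s):=U(s_1g_1+s_2g_2)$ for $s\in\mathbb C^2$. Successive approximation shows that $U(s)$ is an entire function of $s$. Let $\Sigma$ be the set of those $s$ for which $U(s)$ has eigenvalues $\mu,\mu'$, possibly equal, with $\mu\mu'=1$.

On a small ball about a given point choose $\rho>0$ such that $\rho\|U(s)\|<1$ and no eigenvalue has modulus $\rho$. Let $\mu_1(s),\dots,\mu_l(s)$ be the eigenvalues of larger modulus, repeated by multiplicity. Their symmetric functions are holomorphic, hence so is
$$\Delta(s):=\prod_{j,k}\bigl(1-\mu_j(s)\mu_k(s)\bigr).$$
If $\mu\mu'=1$, then $|\mu|,|\mu'|\ge\|U(s)\|^{-1}>\rho$. So on this ball $\Sigma=\{\Delta=0\}$. It follows that the interior of $\Sigma$ is also closed. Since $(1,i)\notin\Sigma$, the interior is empty.

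Consequently $\Delta$ does not vanish identically on any real neighborhood of $0$. For real $s$, an eigenvalue $\mu$ of modulus one is accompanied by the eigenvalue $\bar\mu=1/\mu$. So $p$ is hyperbolic for every real $s\notin\Sigma$. $\Box$

**Theorem 5.7.** *There is a residual set $\Theta_2\subset\Theta_1$ such that for $f\in\Theta_2$ all equilibria and periodic solutions of (1.1) are hyperbolic.*

**Proof.** *Equilibria.* The set of those $f$ whose equilibria in the closed ball of radius $k$ are hyperbolic is open, by compactness. To see that it is dense, first add a small constant to $f$ so that $0$ is a regular value of $y\mapsto f(y,\dots,y)$. Then there are finitely many equilibria in each ball. At each of them the linearization has the form $\dot z(t)=\sum_jB_jz(t-r_j)$ with $r_0=0$. By a small local change of $f$ which keeps the equilibria, replace $B_0$ by $B_0+\varepsilon I$, and $B_j$ by $e^{\varepsilon r_j}B_j$ for $j\ge1$. This shifts all characteristic roots by $\varepsilon$, and so gives hyperbolicity for small $\varepsilon>0$.

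*Periodic solutions.* Fix a chart from Theorem 3.2 (i) and $k\ge0$, and write $\nu=(\xi,c_1,\dots,c_k)$. On the open set where $x$ is nonconstant, consider the countable family of functions of $(\nu,f)$ formed by the components of
$$\dot x(q)-f(\mathbf x(q)),\qquad x(q+c_i)-x(q),\qquad x(0)-(q,\dots,q),\qquad q\in\mathbb Q. \tag{5.5}$$
Consider the points at which some $d+k$ of these functions vanish and have an invertible $\nu$-derivative. By the implicit function theorem and Lindelöf's theorem, these points are covered by countably many graphs of continuous maps $f\mapsto\nu(f)$ with open domains. Each graph is the entire zero set of its system in some open set.

For such a graph let $B$ be the set of those $f$ for which $\nu(f)$ gives a nonhyperbolic periodic solution. This set is closed in the domain. Indeed, along a convergent sequence in $B$, normalize the solutions (2.3) with $|\mu|=1$ so that $|z_0|_C\le2$ and $\operatorname{dist}(z_0,\mathbb C\dot p_0)=1$. By Gronwall's lemma and (2.3), the numbers $\kappa$ are bounded and the functions $z$ are locally uniformly Lipschitz on $[-r,\infty)$. So we can pass to the limit. Hence the relative boundary of $B$ is nowhere dense. Remove all these boundaries from $\Theta_1$, together with the meager set found for equilibria, and call the rest $\Theta_2$.

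Let $f\in\Theta_2$, and suppose $p$ is a nonhyperbolic periodic solution with minimal period $T$. Translate time so that some component of $p$ has a rational value and a nonzero derivative at $0$. Take a chart containing $p$. Let $c_1,\dots,c_k$ be the elements $c$ of $\mathcal S\cap(0,T)$ for which $Z_c$ has interior points.

Suppose $\nu'=(\xi',(c_i'))$ is annihilated by the $\nu$-derivatives of all functions (5.5) which vanish at this point. The corresponding variation $z\in X$ satisfies $Lz=0$, and $z(t+c_i)-z(t)=-c_i'\dot p(t)$ in the interior of $Z_{c_i}$. By Lemma 5.4 and the definition of $X$, it satisfies the hypothesis of Lemma 5.1 (ii). So $z\in\mathbb R\dot p$ by Lemma 5.2 (i). The condition on $x(0)$ gives $z=0$. Hence $T'=0$, $\xi'=0$ and $c_i'=0$.

Therefore $p$ lies on one of our graphs, and $f$ is an interior point of the corresponding set $B$. For small $g\in\mathcal I$, Theorem 3.2 (i) shows that the same $\nu$ represents $p$ and solves the same system for $f+g$. So $\nu(f+g)=\nu(f)$, and $p$ is nonhyperbolic for $f+g$. This contradicts Lemma 5.6. $\Box$

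## 6. Transversality

Let $x$ be a connecting solution, and write $p:=p^-$. The distance between $\hat x(t)$ and $\hat p(t)$ tends to zero as $t\to-\infty$. Put
$$G:=\{t:\ \hat x(t)\notin\hat p(\mathbb R)\}.$$

**Lemma 6.1.** *The set $G$ is not bounded from below.*

**Proof.** If $p$ is constant, this follows from Lemma 4.4 (i). Otherwise let $T$, $\mathcal S$ and $Z_c$ refer to $p$. Suppose that for every sufficiently negative $t$ there is $s$ with $\hat x(t)=\hat p(s)$. By compactness,
$$s-t=c+e,\qquad c\in\mathcal S,$$
where $e\to0$ uniformly as $t\to-\infty$. Two choices of $s$ differ by an element of $\mathcal S=-\mathcal S$, and $\mathcal S+\mathcal S+\mathcal S$ is finite modulo $T$. So $e=e(t)$ does not depend on the choice of $s$ when $t$ is sufficiently negative.

Let $t_k\to t$, $t_k\ne t$, and choose corresponding $s_k$ in a bounded set. Along a subsequence $s_k\to s$ and the corresponding $c$ is constant. For some word, the derivatives of $x\circ w$ at $t$ and of $p\circ w$ at $s$ are equal and nonzero, by Lemma 2.1. Hence $(s_k-s)/(t_k-t)\to1$. This shows $\dot e=0$, so $e=0$.

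Thus, near $-\infty$, $\hat x(t)$ is one of the finitely many points $\hat p(t+c)$, $c\in\mathcal S$. The set $T\mathbb Z\cup\bigcup_c\partial Z_c$ is finite modulo $T$. Let $J$ be a component of its complement, sufficiently far to the left. On $J$, each curve $\hat p(\cdot+c)$ either equals $\hat p$ everywhere or differs from it everywhere. So $\{t\in J:\hat x(t)=\hat p(t)\}$ is open and closed in $J$. It contains the midpoint of $J$, because at the midpoints the nonzero distances between these curves are bounded from below. Hence $x=p$ near $-\infty$, and therefore everywhere. This is a contradiction. $\Box$

**Lemma 6.2.** *For a connecting solution, $t\sim s$ implies $t=s$.*

**Proof.** Suppose $t_*\sim t_*+c$ with $c>0$.

*Step 1. There are pairs $t\sim s$, $t<s$, with $s$ arbitrarily negative and $[t,s]\cap G\ne\emptyset$.*

The intervals $I_k:=[u_1^k(t_*),u_1^k(t_*)+c]$ tend to $-\infty$ and have equivalent endpoints. We are done if infinitely many of them meet $G$. Otherwise $\mathbf x(I_k)\subset\mathbf p(\mathbb R)$ for large $k$. By Lemma 4.4 (i), $p$ is then periodic and is not constant on any interval. So the diameters of the arcs $\mathbf x(I_k)$, and hence their one-dimensional Hausdorff measures, are bounded from below.

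By Lemma 6.1 we may pass to a subsequence in which any two intervals are separated by a point of $G$. Since $\mathbf p(\mathbb R)$ has finite length, every tail of this sequence contains two arcs with an uncountable intersection. Lemma 4.4 (iii) now gives the required pair.

*Step 2. These pairs impose many independent conditions.*

Let $d_0,a_0$ be as in Lemma 2.3 (ii). For $i=0,\dots,d_0$ we choose successively pairs $t_i\sim s_i$ as in Step 1 and functions
$$h_i(t):=\max\bigl\{0,\ \operatorname{dist}(\hat x(t),\hat p(\mathbb R))-\varepsilon_i\bigr\}.$$
Here $\varepsilon_i>0$ is so small that $\int_{t_i}^{s_i}h_i>0$. Each $h_i$ belongs to $V$ and vanishes near $-\infty$. We place each new pair in a half-line on which all previous $h_i$ vanish.

Choose $a\le a_0$ and $b$ so that $[a,b]$ contains all these pairs and all $h_i$ vanish on $(-\infty,a]$. Let $V_a$ consist of the elements of $V$ which vanish on $(-\infty,a]$. Let $V_{ab}$ be the closure of their restrictions in $L^2(a,b)$. By construction the functionals $\int_{t_i}^{s_i}$ are independent on $V_{ab}$. So
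$$V'':=\Bigl\{h\in V_{ab}^n:\ \int_{t_i}^{s_i}h=0,\ i=0,\dots,d_0\Bigr\}$$
has codimension $n(d_0+1)$ in $V_{ab}^n$.

*Step 3. An index count.*

Let $\mathcal W_a$ consist of the elements of $\mathcal W$ which vanish on $(-\infty,a]$. By Theorem 4.5 (i) and Lemma 2.3 (ii), $L\mathcal W_a$ has codimension at most $d_0$ in $V_a^n$. So the closure $V'$ of its restriction to $[a,b]$ has codimension at most $d_0$ in $V_{ab}^n$.

Let $z\in\mathcal W_a$. By (2.2) and Lemma 2.1, every nonempty $Z_c$ contains arbitrarily negative points at which $\dot x\ne0$. Hence all $\delta(c)$ in (4.2) vanish. So $z$ and $\mathbf z$ are constant on equivalence classes, and $\dot z=Lz+Df(\mathbf x)\mathbf z$ restricts to an element of $V''$.

For $h\in L^2(a,b)^n$, solve $Lz=h$ with $z=0$ on $(-\infty,a]$. The map $h\mapsto\dot z$ is injective and has the form $I+K$ with $K$ compact. We have shown that it sends $V'$ into $V''$. As an operator from $V'$ to $V_{ab}^n$ it is an injective compact perturbation of the inclusion. So its range has codimension at most $d_0$. This contradicts Step 2. $\Box$

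We can now prove the main result.

**Theorem 6.3.** *Let $n,m\ge1$, and let $\tau_j\in C^\infty(\mathbb R^{nj},(0,r])$, $j=1,\dots,m$, be given. There is a residual subset of $C^\infty(\mathbb R^{n(m+1)},\mathbb R^n)$ such that for every $f$ in it the equation (1.1)–(1.2) has the following properties:*

(i) *every equilibrium is hyperbolic;*

(ii) *every periodic solution is hyperbolic;*

(iii) *every connecting solution, homoclinic or heteroclinic, is transversal.*

*In particular such $f$ are dense in $C^k(\mathbb R^{n(m+1)},\mathbb R^n)$, with its compact-open topology, for $1\le k\le\infty$.*

**Proof.** Let $f\in\Theta_2$. Statements (i) and (ii) are Theorem 5.7. For a connecting solution, Lemmas 4.4 (iii) and 6.2 show that $\mathbf x$ is injective outside a countable set, so $V=Y$. By Theorem 4.5 (i), $LX=Y^n$, and Lemma 2.3 (iii) gives transversality. Density follows from Baire's theorem. $\Box$

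We note that the proof uses the form (1.2) of the delays, in particular in (2.2) and Lemma 2.1: each delay is a function of the arguments of $f$. It does not cover delays given by arbitrary functionals of the segment $x_t$, which are allowed in [9].
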